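\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\renewcommand{\O}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\kb}{{\bar k}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Frob}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Compatible systems of residual Galois representations over function fields}
\author{Claude}
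\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle, in every rank, the equal characteristic analogue of Khare's
conjecture that integral compatible systems of residual Galois
representations are motivic. Such a system comes from an Anderson motive if
and only if its weights are bounded and the conductor of its member at
$\lambda$ has degree $o(|\lambda|^{1/2})$.

Neither condition can be dropped. In every rank at least two we construct
pure, absolutely irreducible systems, unramified away from $\lambda$, that do
not lift to $\lambda$-adic systems.
\end{abstract}

\section*{Introduction}

A motive over a global field gives a Galois representation modulo each prime
$\lambda$ of its coefficient field, and the characteristic polynomials of a
Frobenius element are the reductions of a single polynomial. For number
fields, Khare conjectured that every integral system of residual
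representations with this compatibility comes from a motive
\cite[Conjecture 1]{Kh1}. In more concrete terms, he predicted that such a
system lifts to a $\lambda$-adic one, has bounded conductor, and is pure if it
is irreducible \cite[Conjecture 2]{Kh1}. He proved this for abelian systems
\cite{Kh1,Kh2}.

The same questions make sense when the base field and the coefficient field
are function fields of the same characteristic. The motives are then those of
Anderson \cite{An}. Khare introduced residual compatible systems in this
setting and raised the abelian case \cite[Section 3]{Kh2}. That case was
solved by B\"ockle \cite{Bo1}, who used it to attach Hecke characters to
Drinfeld modular forms \cite{Bo2}. These arguments depend on class field
theory, and we know of no earlier result for non-abelian systems in this
setting.

Here we treat systems of arbitrary rank. An integral system is motivic exactly
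when its Frobenius eigenvalues have bounded weights and its conductors have
degree $o(|\lambda|^{1/2})$ (see Theorem \ref{main}). No $\lambda$-adic
representation is given in advance, and nothing is assumed about the tame
inertia at $\lambda$. The lifts and the Hodge weights are produced by the
proof. In particular, every tame integral system of bounded weights is motivic.

Without these two conditions the conjectures are false in every rank
$r\ge 2$. Lifting, boundedness of the conductor and purity all fail, even for
absolutely irreducible systems (see Theorem \ref{examples}).

The proof uses the correspondence of Katz \cite{Ka} and Lange--Stuhler
\cite{LS} between representations and vector bundles with a Frobenius
structure. If the bundles of a compatible system form a bounded family, then
the motive is found at a generic point of their closure in a parameter space.
However, the conductor only bounds their degrees by a quantity that grows with
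$\lambda$. To get a uniform bound, we read the Fourier transform of the
Frobenius traces in base $q$, as a function on words. Modulo each $\lambda$ its
Hankel matrix has small rank, and the product formula then forces the rank to
be finite before reduction. This step is modelled on Dwork's rationality proof
\cite{Dw}.

\medskip

Section 1 contains the definitions and the main theorem. Section 2 compares
degrees of Frobenius bundles with ramification, and Section 3 gives the
rationality criterion. In Section 4 we prove boundedness, and in Section 5 we
construct the motive. The counterexamples are in Section 6.

\section{Compatible systems and motives}

Let $k$ be a field with $q$ elements and of characteristic $p$, and let
$k_n\subset\kb$ be its extension of degree $n$. Let $X$ be a smooth projective
geometrically connected curve over $k$, of genus $g$ and with function field
$K$. Fix a non-constant $\theta\in K$. We write $G_K$ for the absolute Galois
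group and $\Fr_x$ for an arithmetic Frobenius at a closed point $x$ of $X$. All
representations are continuous, and ``almost all'' means all but finitely many.

Let $E$ be a finite extension of $k(t)$ and let $\O_E$ be the integral closure
of $k[t]$ in $E$. A maximal ideal $\lambda\subset\O_E$ has residue field
$k_\lambda$, with $|\lambda|=q^{\deg\lambda}$ elements. We write $x\sim\lambda$
if $x$ and $\lambda$ lie over the same prime of $k[\theta]\simeq k[t]$. For
$\alpha\in\bar E$, let $\|\alpha\|$ be the maximum of $|\alpha|$ over all
absolute values of $\bar E$ with $|t|=q$.

A \emph{compatible system} of rank $r$ (an integral strictly compatible system
without defect, in Khare's terminology) consists of
\begin{itemize}
\item a finite set $S$ of closed points of $X$ containing the poles of $\theta$,
\item a monic polynomial $P_x\in\O_E[T]$ of degree $r$ for each $x\notin S$,
\item a semisimple representation $\rho_\lambda:G_K\to\GL_r(k_\lambda)$ for
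each $\lambda$.
\end{itemize}
For $x\notin S$ with $x\not\sim\lambda$, we require that $\rho_\lambda$ be
unramified at $x$ and that $\rho_\lambda(\Fr_x)$ have characteristic polynomial
$P_x\bmod\lambda$.

For a $k$-algebra $B$, let $\sigma$ be the endomorphism
$a\otimes b\mapsto a^q\otimes b$ of $K\otimes_kB$. A \emph{motive} with
coefficients in $E$ is a finitely generated projective $K\otimes_k\O_E$-module
$M$ with a $\sigma$-linear map $\tau$, such that the cokernel of
$\tau:\sigma^*M\to M$ is killed by a power of $t-\theta^{q^s}$ for some
$s\ge0$. This is an effective $t$-motive \cite{An,Ta} with multiplication by
$\O_E$ over the field $K^{1/q^s}$, which has the same Galois group and the same
places as $K$.

A motive spreads out over an open subset of $X$. So for almost all $x$ we have
the characteristic polynomial $P_x(M)\in\O_E[T]$ of $\tau^{\deg x}$ on the
reduction of $M$ at $x$. The Tate modules of $M$ form a strictly compatible
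system of $\lambda$-adic representations with these polynomials (see
\cite{Ga,Ta}). We call a compatible system \emph{motivic} if there is a motive
$M$, with coefficients in a finite extension of $E$, such that $P_x=P_x(M)$ for
almost all $x$. By the theorems of Chebotarev and Brauer--Nesbitt, the
$\rho_\lambda$ are then, after extension of scalars, the semisimplified
reductions of the Tate modules of $M$.

Let $\rho$ be a representation with finite image on an $r$-dimensional space
$V$, and let $G_x^u$ be the ramification groups at $x$ in the upper numbering.
The degree of the Artin conductor of $\rho$ is
$$\ff(\rho)=\sum_x\deg x\int_{-1}^\infty\operatorname{codim}V^{G_x^u}\,du .$$
All places count, so $\ff(\rho_\lambda)$ includes those with $x\sim\lambda$. If
$\rho$ is ramified at $x$, its \emph{highest break} is
$u_x(\rho)=\sup\{u:\rho(G_x^u)\ne1\}$, and the integral lies between
$1+u_x(\rho)$ and $r(1+u_x(\rho))$. At unramified places we put $u_x(\rho)=0$.

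\begin{Theorem}\label{main}
A compatible system is motivic if and only if it satisfies both of the
following conditions.
\begin{enumerate}
\item[\rm(W)] There is a constant $c$ such that $\|\alpha\|\le c^{\deg x}$ for
every $x\notin S$ and every root $\alpha$ of $P_x$.
\item[\rm(R)] $\ff(\rho_\lambda)=o(|\lambda|^{1/2})$ as $|\lambda|\to\infty$.
\end{enumerate}
In that case $u_x(\rho_\lambda)$ is bounded independently of $x$ and $\lambda$.
\end{Theorem}

The places $x\sim\lambda$ have total degree at most
$[K:k(\theta)]\deg\lambda$. So if the highest breaks are bounded, then
$\ff(\rho_\lambda)=O(\deg\lambda)$. This gives the following consequence.

\begin{Corollary}
A compatible system satisfying {\rm(W)} and {\rm(R)} lifts, after enlarging $E$
and $S$, to a strictly compatible system of $\lambda$-adic representations. The
part of its conductor away from $\lambda$ is bounded. This applies to every
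tamely ramified system satisfying {\rm(W)}.
\end{Corollary}

\section{Frobenius bundles and ramification}

For a field $L\supset k$, let $F:X_L\to X_L$ be the base change of the $q$-th
power Frobenius of $X$. It is an $L$-morphism with zero differential, and it
acts on functions by $\sigma$. A \emph{Frobenius bundle} on $X_L$ is a vector
bundle $\cE$ with an injective map $\tau:F^*\cE\to\cE$. If $L\supset\kb$ and
$\xi\in X(k_n)$, then $\tau^n$ is a linear endomorphism of the fibre $\cE_\xi$.

Let $L$ be a finite extension of $k$, or $L=\kb$. A \emph{$\tau$-module} over
the field $K\otimes_kL$ is a finite-dimensional vector space with a
$\sigma$-linear endomorphism whose image spans it. For a representation $\rho$
on an $L$-vector space $V$ with the discrete topology, put
$$M(\rho)=(K^{\rm sep}\otimes_kV^\vee)^{G_K},$$
with $\tau$ the $q$-th power map on the first factor. By
\cite[Proposition 4.1.1]{Ka} this is an exact anti-equivalence between
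representations and $\tau$-modules, compatible with tensor products. (The cited
statement is the case $L=k$. The general case follows by carrying along the
action of $L$ and passing to the union.) If $\tau$ has matrix $\Phi$, then $V$
is the space of row vectors $y$ over $K^{\rm sep}\otimes_kL$ with
$\sigma(y)=y\Phi$. The same equivalence holds over the residue fields $k_x$. If
$\Phi$ is invertible over $\O_{X,x}\otimes_kL$, then $\rho$ is unramified at
$x$ and the equivalence commutes with reduction at $x$.

For $L=\kb$, a \emph{model} of $\rho$ is a Frobenius bundle on $X_\kb$ with
generic fibre $M(\rho)$. Let $G$ be the image of $\rho$ and let $\pi:Y\to X$ be
the corresponding Galois cover of smooth curves. Then
$$\cE_\rho=(\pi_*\O_Y\otimes_kV^\vee)^G$$
is a model. It is a version of Gardeyn's maximal model \cite{Ga}. We put
$\delta(\rho)=-\deg\cE_\rho$.

\begin{Lemma}\label{model}
Let $\rho$ be a representation of dimension $r$ over $\kb$.
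\begin{enumerate}
\item Every subsheaf of a model has degree $\le0$.
\item Every model of $\rho$ is contained in $\cE_\rho$.
\item $\delta(\rho)\le r\,\ff(\rho)$.
\item If $\rho$ is unramified at $x$ and $\xi\in X(k_n)$ lies over $x$, then
$\tau^n$ on $(\cE_\rho)_\xi$ has the same characteristic polynomial as
$\rho(\Fr_x)^{n/\deg x}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\cG$ is a subsheaf of a model, then so is $(F^n)^*\cG$, which has degree
$q^n\deg\cG$. Degrees of subsheaves of a fixed bundle are bounded above, and
(1) follows.

Local sections of a model are $V^\vee$-valued rational functions on $Y_\kb$
whose poles have uniformly bounded order. Since $\tau$ multiplies orders of
poles by $q$, there are no poles. This proves (2).

Let $\mathfrak d$ be the different of $\pi$. Take a local basis $(b_i)$ of
$\pi_*\O_Y$ and the dual basis $(b_i^*)$ of $\pi_*\mathfrak d^{-1}$. For
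$\gamma\in G$, the sum $\sum_ib_i\gamma(b_i^*)$ is $1$ if $\gamma=1$ and $0$
otherwise. Hence for $a\in\mathfrak d$ and $v\in V^\vee$ we have
$$a\otimes v=\sum_ib_i\sum_{\gamma\in G}\gamma(b_i^*a\otimes v).$$
The inner sums are sections of $\cE_\rho$. So the cokernel of the injection
$\pi^*\cE_\rho\to\O_Y\otimes_kV^\vee$ is killed by $\mathfrak d$. The formula
for the different \cite[IV, Proposition 4]{Se} now gives
$$\delta(\rho)\le\frac{r\deg\mathfrak d}{|G|}
=r\sum_x\deg x\int_{-1}^\infty\Bigl(1-\frac1{|\rho(G_x^u)|}\Bigr)du
\le r\,\ff(\rho).$$

In (4), evaluation at a point $\eta\in Y(\kb)$ over $\xi$ identifies the fibre
with $V^\vee$. For an invariant section $s$ we have
$(\tau^ns)(\eta)=s(F^n\eta)=\Fr_x^{-n/\deg x}s(\eta)$. Thus $\tau^n$ is the
transpose of $\rho(\Fr_x)^{n/\deg x}$.
\end{proof}

We call a family of representations over $\kb$ \emph{bounded} if the dimension
and $\delta$ are bounded on it. For $a\in\mathbb Z$, let $\rho^{(p^a)}$ be
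obtained from $\rho$ by raising the matrix entries to the power $p^a$.

\begin{Lemma}\label{bounded}
Boundedness is preserved by direct sums and tensor products of two families, by
subquotients, and by $\rho\mapsto\rho^{(p^a)}$ for fixed $a$.

Moreover, let $(\rho_\lambda)$ be a family of semisimple representations of
dimension $r$. Assume that for each $1\le i\le r$ there is a bounded family
$(\psi_{i,\lambda})$ with $\Tr\bigwedge^i\rho_\lambda=\Tr\psi_{i,\lambda}$.
Then $(\rho_\lambda)$ is bounded.
\end{Lemma}

\begin{proof}
Sums and tensor products of models are models, so for these operations we can
use Lemma \ref{model}(2). Given an exact sequence $0\to M'\to M\to M''\to0$, a
model of $M$ induces models of $M'$ and $M''$. Their degrees are $\le0$ and add
up to its degree. This deals with subquotients. The representation $\rho^{(p)}$
is contained in $\operatorname{Sym}^p\rho$. Conjugating models by
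$\operatorname{Gal}(\kb/k)$ shows that $\delta(\rho^{(1/q)})=\delta(\rho)$.
These two twists generate all the others.

For the second assertion we omit the index $\lambda$. The traces of bounded
families form a ring, since $-1=p-1$ in $\kb$. Write
$\rho=\bigoplus_{p^a\le r}\rho_a^{\oplus p^a}$, where every irreducible
constituent of $\rho_a$ has multiplicity prime to $p$ in $\rho_a$. Assume by
induction that $\rho'=\bigoplus_{b<a}\rho_b^{\oplus p^b}$ is bounded. In the
identity
$$\frac{\det(1-T\rho)}{\det(1-T\rho')}=\prod_{b\ge a}\det(1-T\rho_b)^{p^b},$$
the coefficient of $T^{p^a}$ on the right is $-\Tr\rho_a^{(p^a)}$. On the left
it is a universal integral polynomial in the traces of exterior powers of
$\rho$ and $\rho'$. Hence $\Tr\rho_a^{(p^a)}=\Tr\psi$ with $\psi$ bounded.

Traces of distinct irreducible representations over $\kb$ are linearly
independent. Since the multiplicities in $\rho_a^{(p^a)}$ are prime to $p$, each
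of its constituents occurs in $\psi$. Therefore $\rho_a^{(p^a)}$ is bounded, and
so is $\rho_a$.
\end{proof}

For a square matrix $\Psi$ of rational functions we write
$\Psi^{[n]}=\Psi\,\sigma(\Psi)\cdots\sigma^{n-1}(\Psi)$.

\begin{Lemma}\label{matrix}
Let $D$ be an effective divisor on $X$ and let $\Psi$ be an $N\times N$ matrix
with entries in $H^0(X_\kb,\O(D))$, not necessarily invertible. There is a
representation $\psi$ with $\dim\psi\le N$ and $\delta(\psi)\le Nq^N\deg D$
such that $\Tr\psi(\Fr_x)=\Tr\Psi^{[\deg x]}(\xi)$ for almost all $x$ and all
$\xi$ over $x$.
\end{Lemma}

\begin{proof}
Since $F^*D=qD$, the operator $\tau=\Psi\sigma$ defines a map $F^*\cG\to\cG$,
where $\cG=\O(-D)^N$. Let $\cE\subset\cG$ be the image of $\tau^N$. The ranks of
the images of $\tau^i$ are constant for $i\ge N$, so $\cE$ is a model of some
representation $\psi$. It is a quotient of $\O(-q^ND)^N$, which gives the bound
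on $\delta(\psi)$. Outside a finite set, $\cE$ is a subbundle of $\cG$ and
equals $\cE_\psi$. As $\tau$ is nilpotent on $\cG/\cE$, the assertion about
traces follows from Lemma \ref{model}(4).
\end{proof}

We also need a bound in the other direction. It is obtained by Fontaine's
method \cite{Fo}.

\begin{Lemma}\label{break}
Let $L/k$ be finite and let $\rho$ be the representation given by
$\Phi\in\GL_r(K\otimes_kL)$. Let $\varpi$ be a uniformizer at $x$ and $b\ge0$
an integer. If $\varpi^b\Phi$ and $\varpi^b\Phi^{-1}$ have entries in
$\O_{X,x}\otimes_kL$, then $u_x(\rho)\le2qb+1$.
\end{Lemma}

\begin{proof}
Let $v$ be the valuation on an algebraic closure of the completion $K_x$ with
$v(\varpi)=1$. We use the following criterion
(\cite[Proposition 1.5]{Fo}; see also \cite{Yo}). Let $K'/K_x$ be a finite
Galois extension and $m$ a positive integer. Suppose that $K'$ embeds in every
algebraic extension $K''/K_x$ that admits an $\O_{K_x}$-algebra map
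$\O_{K'}\to\O_{K''}/\varpi^m$. Then the upper breaks of $K'/K_x$ are at most $m$.

Multiply the basis by $\varpi^b$, choose a basis of $L$ over $k$, and put
$e=qb$. The space of $\rho$ becomes the set of solutions of $y^{(q)}=y\Theta$,
where $\Theta$ and $\varpi^e\Theta^{-1}$ are matrices over $\O_{K_x}$ and
$y^{(q)}$ is the vector of $q$-th powers. Let $K'$ be the field generated by the
solutions. A non-zero solution satisfies $0\le v(y)\le e$, where $v(y)$ is the
least valuation of a coordinate.

Take $m=2e+1$ and a map $\eta:\O_{K'}\to\O_{K''}/\varpi^m$. For a solution $y$,
lift $\eta(y)$ to a vector $y_0$ over $\O_{K''}$. The map
$z\mapsto z^{(q)}\Theta^{-1}$ is a contraction of the ball $v(z-y_0)\ge e+1$.
So this ball contains a unique solution $y'$, defined over
$K_x(y_0)\subset K''$. The map $y\mapsto y'$ is additive. If $y\ne0$, some
coordinate of $y$ divides $\varpi^e$. The same then holds for $\eta(y)$, so
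$y'\ne0$. Thus $K''$ contains all the solutions, and the criterion applies.
\end{proof}

\section{A rationality criterion}

Let $I$ be a finite alphabet and let $I^*$ be the set of words in it. We write
$|w|$ for the length of a word. The \emph{rank} of a function $m$ from $I^*$ to
a domain is the rank of its Hankel matrix $(m(uv))_{u,v\in I^*}$.

For matrices $(A_j)_{j\in I}$ and $w=j_0\ldots j_{n-1}$, put
$A_w=A_{j_0}\cdots A_{j_{n-1}}$. A \emph{presentation of size $N$} of $m$ is an
expression $m(w)=\alpha A_w\beta$ with a row $\alpha$, a column $\beta$ and
$N\times N$ matrices $A_j$ over a field (see \cite{BR}). It gives $\rk m\le N$.
If such an $m$ vanishes on words of length $<N$, then $m=0$, because the rows
$\alpha A_w$ with $|w|<N$ span all the rows $\alpha A_w$.

The next result is a version for words of the criteria of Kronecker and
Borel--Dwork \cite{Dw}. For sequences, divisibility of Hankel determinants by
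many primes is also used in work on Ruzsa's conjecture, for example in \cite{DR}.

\begin{Proposition}\label{criterion}
Let $m:I^*\to\O_E$ satisfy $\|m(w)\|\le c^{|w|}$ for some $c\ge1$. Put
$$\vartheta(y)=\sum_{\rk(m\bmod\lambda)\le y}\deg\lambda\ \in[0,\infty].$$
If $\vartheta(y)/y\to\infty$ as $y\to\infty$, then $m$ has finite rank.
\end{Proposition}

\begin{proof}
Let $h(\ell)$ be the rank of $H_\ell=(m(uv))_{|u|,|v|\le\ell}$. Suppose that
$h=h(\ell)>0$ and take a non-zero $h\times h$ minor $\Delta$. We have
$\|\Delta\|\le c^{2\ell h}$. By the product formula
$$\sum_\lambda\ord_\lambda(\Delta)\deg\lambda\le c_1\ell h,$$
with $c_1$ independent of $\ell$. If $\rk(m\bmod\lambda)\le h/2$, then the
Smith normal form over the local ring at $\lambda$ shows that
$\ord_\lambda\Delta\ge h/2$. Hence $\vartheta(h/2)\le2c_1\ell$, and therefore
$h(\ell)=o(\ell)$.

For large $\ell$ we have $h(2\ell)<\ell$, so $h(i)=h(i+1)$ for some
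$\ell\le i<2\ell$. Let $W$ be the span over $E$ of the rows $R_u$ of $H_{i+1}$.
By the equality of ranks, $W$ is spanned by the $R_u$ with $|u|\le i$, and an
element of $W$ is determined by its values on words of length $\le i$.

For a letter $j$, the rule $R_u\mapsto R_{uj}$ for $|u|\le i$ defines an
endomorphism of $W$. Indeed, if $\sum c_uR_u=0$, then
$\sum c_uR_{uj}(v)=\sum c_uR_u(jv)=0$ for $|v|\le i$, and so
$\sum c_uR_{uj}=0$. Apply these endomorphisms successively to the row of the
empty word, and evaluate at the empty word. This gives a function $m_\ell$ with
a presentation of size $\le h(2\ell)$ that agrees with $m$ on words of length
$\le\ell$.

For large $\ell$, the function $m_{\ell+1}-m_\ell$ has a presentation of size
$\le\ell$ and vanishes on words of length $\le\ell$. So it is zero. It follows
that $m=m_\ell$ for large $\ell$.
\end{proof}

We say that $m:I^*\to\kb$ is a \emph{trace of size $N$} if there are
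$N\times N$ matrices $A_j$ over $\kb$ with $m(w)=\Tr A_w$ for all non-empty $w$.

\begin{Lemma}\label{size}
A trace of size $N$ has rank at most $N^2+1$. Conversely, if a trace of some
size has rank at most $h$, then it is a trace of size at most $p(h+1)$.
\end{Lemma}

\begin{proof}
Semisimplify the module over the free algebra $\kb\langle I\rangle$ defined by
the $A_j$, and reduce the multiplicities modulo $p$. For non-empty $w$ we get
$m(w)=\sum_We_W\Tr(w|W)$, with distinct simple modules $W$ and $0<e_W<p$. The
free algebra maps onto $\prod_W\operatorname{End}W$, and the form
$\sum_We_W\Tr(ab|W)$ on this product is non-degenerate. So the right hand side
has rank $\sum_W(\dim W)^2$. Its Hankel matrix differs from that of $m$ in at
most one entry. Both assertions follow.
\end{proof}

\section{Moments of Frobenius traces}

This section proves the following theorem. It does not involve $\theta$, and it
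allows a sparse set of primes.

\begin{Theorem}\label{bundle}
Let $S$ be a finite set of closed points of $X$, and let $P_x\in\O_E[T]$, for
$x\notin S$, be monic polynomials of degree $r$ satisfying {\rm(W)}. Let
$\Lambda$ be a set of maximal ideals of $\O_E$. For each $\lambda\in\Lambda$ let
$S_\lambda$ be a finite set of closed points, and let
$\rho_\lambda:G_K\to\GL_r(k_\lambda)$ be semisimple, unramified outside
$S\cup S_\lambda$, with Frobenius polynomials $P_x\bmod\lambda$ there. Put
$N_\lambda=\ff(\rho_\lambda)+\deg S_\lambda$. Assume that each $x$ lies in only
finitely many $S_\lambda$, and that
\begin{equation}\label{many}
\frac1{y^2}\sum_{\lambda\in\Lambda,\ N_\lambda\le y}\deg\lambda
\longrightarrow\infty\qquad(y\to\infty).
\end{equation}
Then there are a finite extension $E'/E$ and a Frobenius bundle $\cE$ of rank
$r$ on $X_{E'}$ such that, for every $x\notin S$, the map $\tau^{\deg x}$ has
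characteristic polynomial $P_x$ on the geometric fibres of $\cE$ over $x$.
\end{Theorem}

Choose a non-empty affine open $U\subset X\setminus S$ and an immersion
$z=(z_1,\ldots,z_d):U\to\mathbb G_m^d$ over $k$. Our alphabet is
$I=\{0,\ldots,q-1\}^d$. A word $w=j_0\ldots j_{n-1}$ gives the exponent
$e(w)=\sum q^ij_i$, and this identifies the words of length $n$ with
$\{0,\ldots,q^n-1\}^d$. For a sequence $a$ of functions $a_n:U(k_n)\to\kb$,
$n\ge1$, we define its \emph{moments} by $m_a(\emptyset)=0$ and
$$m_a(w)=\sum_{\xi\in U(k_n)}z(\xi)^{e(w)}a_n(\xi),\qquad n=|w|.$$

\begin{Lemma}\label{moments}
Let $\rho$ be a representation of dimension $r$ over $\kb$, unramified on
$U\setminus\Sigma$ for a finite set $\Sigma\subset U$. For each closed point $x$
of $U$ let $B_x$ be an $r\times r$ matrix over $\kb$, equal to $\rho(\Fr_x)$ if
$x\notin\Sigma$. Put $a_n(\xi)=\Tr B_x^{n/\deg x}$ for $\xi\in U(k_n)$ over $x$.
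Then $m_a$ is a trace of size at most $C(\ff(\rho)+\deg\Sigma+1)$, where $C$
depends only on $U$, $z$ and $r$.
\end{Lemma}

\begin{proof}
We use the Woods Hole formula \cite[III, 6.12]{SGA5} for $F^n$. It says that for
a vector bundle $\cG$ on $X_\kb$ and a map $u:(F^n)^*\cG\to\cG$,
$$\sum_{\xi\in X(k_n)}\Tr(u|\cG_\xi)=\Tr(u|H^0(\cG))-\Tr(u|H^1(\cG)).$$

Let $D_0$ be an effective divisor with support $X\setminus U$ that bounds the
poles of all $z^j$, $j\in I$. Put $D=2D_0+\Sigma$ and $\cG=\cE_\rho(-D)$. We have
$qD-D_0\ge D+D_{\rm red}$. So each $z^j\tau$ is a map $F^*\cG\to\cG$ that
vanishes at the points of $D$. Let $A_j$ be the linear endomorphism that it
induces on $H^1(\cG)$. For $|w|=n$, the product $A_w$ is induced by
$z^{e(w)}\tau^n$. By Lemma \ref{model}(1) we have $H^0(\cG)=0$. So by Lemma
\ref{model}(4), the points outside $\Sigma$ contribute $-\Tr A_w=(p-1)\Tr A_w$
to $m_a(w)$. By Riemann--Roch and Lemma \ref{model}(3),
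$$\dim H^1(\cG)=\delta(\rho)+r(\deg D+g-1)\le r(\ff(\rho)+\deg D+g).$$

For $x\in\Sigma$, put $b_\xi=B_x$ for one point $\xi$ over $x$ and $b_\xi=1$ for
the others. On $\bigoplus_{\xi\mapsto x}\kb^r$, let $A'_j$ map the summand at
$F\xi$ to the summand at $\xi$ by $z(\xi)^jb_\xi$. The points over $x$
contribute $\Tr A'_w$, which is a trace of size $r\deg x$. Taking direct sums
gives the lemma.
\end{proof}

\begin{Lemma}\label{inversion}
Assume that $m_a$ is a trace of size $N$. Then there is a representation $\psi$
with $\Tr\psi(\Fr_x)=a_{\deg x}(\xi)$ for almost all $x$ and all $\xi$ over $x$,
such that $\dim\psi$ and $\delta(\psi)$ are bounded in terms of $U$, $z$ and $N$.
\end{Lemma}

\begin{proof}
Write $m_a(w)=\Tr A_w$. The map $z$ embeds $U(k_n)$ in the group
$(k_n^\times)^d$, whose order is $(-1)^d$ in $k$. The characters of this group
are indexed by $\{1,\ldots,q^n-1\}^d$. By Fourier inversion,
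$$a_n(\xi)=(-1)^d\sum_wm_a(w)\,z(\xi)^{-e(w)},$$
where $w$ runs over the words of length $n$ for which no coordinate of $e(w)$ is
zero. For $J\subset\{1,\ldots,d\}$, let $I_J$ be the set of letters whose
coordinates in $J$ vanish, and put $\Psi_J=\sum_{j\in I_J}z^{-j}A_j$. Inclusion
and exclusion gives
$$a_n(\xi)=\sum_J(-1)^{d-|J|}\Tr\Psi_J^{[n]}(\xi).$$
Let $\Psi$ be the direct sum of the $\Psi_J$, each taken once or $p-1$ times
according to its sign. Its size is at most $2^dpN$, and its poles are bounded by
a divisor depending only on $z$. Now apply Lemma \ref{matrix}.
\end{proof}

\medskip

\emph{Proof of Theorem \ref{bundle}.}

Choose a $k$-embedding $k_\lambda\to\kb$ for each $\lambda$, and regard
$\rho_\lambda$ as a semisimple representation over $\kb$. We first show that the
family $(\rho_\lambda)$ is bounded.

Fix $1\le i\le r$, and let $B_x$ be the $i$-th exterior power of the companion
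matrix of $P_x$. Put $m(\emptyset)=0$, and for $|w|=n\ge1$ put
$$m(w)=\sum_{x\in U,\ \deg x\mid n}
\Tr_{k_x/k}\bigl(z(x)^{e(w)}\bigr)\Tr B_x^{n/\deg x}\ \in\O_E .$$
By (W) we have $\|m(w)\|\le c^{in}$. The reduction of $m$ modulo
$\lambda\in\Lambda$ is the function $m_a$ of Lemma \ref{moments} for
$\bigwedge^i\rho_\lambda$ and $\Sigma=S_\lambda\cap U$. The highest breaks of
$\bigwedge^i\rho_\lambda$ do not exceed those of $\rho_\lambda$, so
$\ff(\bigwedge^i\rho_\lambda)\le2^r\ff(\rho_\lambda)$. Lemmas \ref{moments} and
\ref{size} therefore give
$$\rk(m\bmod\lambda)\le C'(N_\lambda+1)^2$$
with $C'$ independent of $\lambda$. By (\ref{many}) and Proposition
\ref{criterion}, $m$ has finite rank $h$.

Hence $\rk(m\bmod\lambda)\le h$ for every $\lambda\in\Lambda$. By Lemma
\ref{size}, $m\bmod\lambda$ is a trace of size at most $p(h+1)$. Lemma
\ref{inversion} and Chebotarev's theorem give a bounded family
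$(\psi_{i,\lambda})$ with $\Tr\psi_{i,\lambda}=\Tr\bigwedge^i\rho_\lambda$. This
holds for every $i$, so by Lemma \ref{bounded} there is a constant $b$ with
$\delta(\rho_\lambda)\le b$ for all $\lambda\in\Lambda$.

By Lemma \ref{model}(1), every quotient bundle of $\cE_{\rho_\lambda}$ has degree
at least $-b$. Let $D$ be a divisor on $X$ of degree greater than $b+2g$. By
Serre duality, $\cE_{\rho_\lambda}(D)$ is globally generated and has no $H^1$.
So these bundles occur in finitely many Quot schemes. Over the loci where the
universal quotient is a bundle, the maps $F^*\cE\to\cE$ are parametrized by a
scheme of finite type, and injectivity is an open condition. We obtain a
$k$-scheme $Q$ of finite type with a family of Frobenius bundles on $X\times Q$,
in which $\cE_{\rho_\lambda}$ is the fibre at a point $y_\lambda\in Q(\kb)$.

Consider the closure of the set of points $(\lambda,y_\lambda)$ in
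$(\Spec\O_E\times_kQ)_\kb$. By (\ref{many}) the set $\Lambda$ is infinite, so
some irreducible component $Z$ of the closure dominates $\Spec\O_E$. Give $Z$
its reduced structure. The points $(\lambda,y_\lambda)$ that lie on $Z$ are dense
in it, and remain so after finitely many are removed.

Let $x\notin S$ and let $\xi\in X(\kb)$ lie over $x$. The characteristic
polynomial of $\tau^{\deg x}$ along $\{\xi\}\times Z$ has coefficients in
$\O(Z)$. By Lemma \ref{model}(4), it agrees with $P_x$ at every
$(\lambda,y_\lambda)\in Z$ with $x\notin S_\lambda$. So it equals $P_x$. Finally,
take an $\bar E$-point of $Z$ lying over the inclusion $\O_E\subset\bar E$. Its
image in $Q$ is defined over a finite extension $E'$ of $E$, and it gives the
required bundle. \qed

\section{Construction of the motive}

We now pass from a Frobenius bundle to a motive. This uses the integrality of
the $P_x$ and the relation $x\sim\lambda$.

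\begin{Proposition}\label{motive}
Suppose that the polynomials of a compatible system come from a Frobenius bundle
$\cE$ on $X_{E'}$ as in Theorem \ref{bundle}. Then the system is motivic.
\end{Proposition}

\begin{proof}
Extending scalars, we can assume that $E'=E$. Compatibility implies that
\begin{equation}\label{unit}
P_x(0)\notin\lambda\quad\hbox{if $x\notin S$ and $x\not\sim\lambda$.}
\end{equation}
The ring $R=K\otimes_k\O_E$ is a Dedekind domain. Its maximal ideals are the
ideals $\lambda R$ and the maximal ideals of the localization $K\otimes_kE$. Let
$M$ be an $R$-lattice whose localization is the restriction of $\cE$ to
$\Spec(K\otimes_kE)$. We write $\tau M$ for the $R$-span of $\tau(M)$. Then
$\tau M\subset M$ at the primes of the second kind, and $\tau M=M$ at almost all
primes. We will modify $M$ at finitely many primes. This does not affect the
characteristic polynomials at almost all $x$.

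\smallskip

\emph{Step 1. We can arrange that $\tau M=M$ at every $\lambda R$.}

Fix $\lambda$ and a uniformizer $\varpi\in\O_E$ at $\lambda$. For a small affine
open $U\subset X\setminus S$, the module $M$ extends to a projective
$\O(U)\otimes\O_E$-module $\cM$ with $\cM\otimes_{\O_E}E=\Gamma(U_E,\cE)$. After
shrinking $U$, the $\lambda$-adic completion of $\cM$ is free over
$B=(\O(U)\otimes k_\lambda)[[\varpi]]$. The matrix $\Phi$ of $\tau$ has entries
in $\varpi^{-b}B$ for some $b\ge0$.

Let $x\in U$ and $\Gamma=(k_x\otimes k_\lambda)[[\varpi]]^r$. This is a free
$k_x[[\varpi]]$-module of rank $h=r\deg\lambda$, and $\tau$ acts semilinearly on
$\Gamma[1/\varpi]$. Put $\Gamma_i=\Gamma+\tau\Gamma+\cdots+\tau^i\Gamma$. Since
$P_x(\tau^{\deg x})=0$ and $P_x$ is monic and integral, the union
$\Gamma_\infty$ of the $\Gamma_i$ is a lattice. The images of the $\Gamma_i$ in
the $h$-dimensional space $\Gamma_\infty/\varpi\Gamma_\infty$ increase strictly
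until they fill it. By Nakayama's lemma,
$\Gamma_\infty=\Gamma_h\subset\varpi^{-bh}\Gamma$. (This is the usual lattice
argument from the theory of $F$-crystals.)

The bound does not depend on $x$, and $\O(U)\otimes k_\lambda$ is reduced. Hence
all $\Phi^{[n]}$ have entries in $\varpi^{-bh}B$. So, locally at $\lambda R$, the
sum $\sum_{n\ge0}\tau^nM$ is a $\tau$-stable lattice. The valuation $v$ of
$\det\tau$ at $\lambda R$ does not depend on the lattice, and
$\ord_\lambda P_x(0)=v\deg x$ for almost all $x$. By (\ref{unit}) we get $v=0$.
So the new lattice is spanned by its image under $\tau$. We make this
replacement at the finitely many $\lambda$ where it is needed.

\smallskip

\emph{Step 2. If $\fq$ is in the support of $M/\tau M$, then $t=\theta^{q^i}$ in
the perfect closure of $R/\fq$ for some $i\in\mathbb Z$.}

By Step 1, $\fq$ defines an integral curve $Z\subset X\times\Spec\O_E$ that
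dominates both factors. Spread out $(M,\tau)$ over $U\times\Spec\O_E$ for a
small open $U\subset X\setminus S$. At a closed point of $Z$ over $(x,\lambda)$
with $x\in U$, the map $\tau$ is not surjective. Hence $P_x(0)\in\lambda$, and
$x\sim\lambda$ by (\ref{unit}). Thus at almost all points of $Z(\kb)$ the values
of $t$ and $\theta$ are conjugate over $k$.

If such a point is defined over $k_n$, it is a zero of $t-\theta^{q^i}$ or of
$\theta-t^{q^i}$ for some $0\le i\le n/2$. If no function of this form vanishes
identically on $Z$, these functions have $O(q^{n/2})$ zeros in total. But by
Weil's bound $|Z(k_n)|\ge q^n/2$ for infinitely many $n$. This proves the claim.

\smallskip

\emph{Step 3. We can move the support to $t=\theta^{q^s}$.}

The integer $i$ of Step 2 is unique, since $\theta$ is transcendental over $k$.
Call it the level of $\fq$. Choose $s\ge0$ at least as large as all the levels in
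the support. Let $\fq$ be a prime of least level in the support, and suppose
that its level is $i<s$. Let $M'$ be the lattice that equals $\tau M$ at $\fq$
and $M$ elsewhere. Then
$$\tau M'\subset\tau M\subset M'\subset M .$$
The support of $M'/\tau M$ is the old support with $\fq$ removed. The module
$\tau M/\tau M'\simeq\sigma^*(M/M')$ is supported at primes containing
$\sigma(\fq)$, and these have level $i+1$. After finitely many such replacements,
every prime in the support has level $s$. Then $M/\tau M$ is killed by a power
of $t-\theta^{q^s}$.
\end{proof}

\medskip

\emph{Proof of Theorem \ref{main}.}

Assume (W) and (R), and put $S_\lambda=\{x:x\sim\lambda\}$. Then
$N_\lambda=o(|\lambda|^{1/2})$. So for any fixed $C$ and large $y$, every
$\lambda$ with $|\lambda|\le Cy^2$ has $N_\lambda\le y$. The prime number theorem
for $E$ gives a constant $c_E>0$ with
$\sum_{|\lambda|\le Y}\deg\lambda\ge c_EY$ for large $Y$. Hence (\ref{many})
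holds. By Theorem \ref{bundle} and Proposition \ref{motive}, the system is
motivic.

Conversely, let the system come from a motive $M$. Regard $M$ as a free
$K[t]$-module and let $\Phi$ be the matrix of $\tau$. Then
$\det\Phi=a(t-\theta^{q^s})^e$ with $a\in K^\times$. For almost all $x$, each root
of $P_x$ is an eigenvalue of $\Phi^{[\deg x]}(\xi)$ for some $\xi$ over $x$. The
entries of this matrix are polynomials in $t$ of degree at most
$\deg x\cdot\deg_t\Phi$. This gives (W).

Let $\fp$ be the prime of $k[t]$ below $\lambda$. The kernel of $\rho_\lambda$
contains the kernel of the representation given by $\Phi\bmod\fp$. At a pole $x$
of $\theta$, the inverse of $t-\theta^{q^s}$ lies in $\O_{X,x}\otimes k_\fp$. At
any other $x$, the element $t-\theta^{q^s}$ divides $\fp(\theta)^{q^s}$, whose
order at $x$ is at most $q^s[K:k(\theta)]$. So the orders of the poles of
$\Phi\bmod\fp$ and of its inverse are bounded independently of $x$ and $\fp$. By
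Lemma \ref{break} the numbers $u_x(\rho_\lambda)$ are bounded. This gives the
last assertion of the theorem, and hence (R). \qed

\section{Systems that do not lift}

In this section $K=k(\theta)$, $E=k(t)$ and $S=\{\infty\}$. We identify both the
finite places $x$ and the primes $\lambda$ with monic irreducible polynomials.
Then $x\sim\lambda$ means $x=\lambda$.

\begin{Theorem}\label{examples}
Let $r\ge2$. For each of the three properties below, there is a compatible
system of rank $r$ with that property such that all $\rho_\lambda$ are absolutely
irreducible and the following holds. For no $\lambda$ is there a representation
over a finite extension of $E_\lambda$ that is unramified, with Frobenius
polynomial $P_x$, at almost all $x$. In particular, the system is not motivic.
\begin{enumerate}
\item Each $\rho_\lambda$ is unramified outside $\lambda$ and split at $\infty$,
and all roots of $P_x$ have absolute value $q^{(q-1)\deg x}$.
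\item Each $\rho_\lambda$ is unramified outside $\lambda$ and split at $\infty$,
and the highest breaks are bounded, but {\rm(W)} fails.
\item Each $\rho_\lambda$ is tame at $\lambda$, and all roots of $P_x$ have
absolute value $q^{(q-1)\deg x}$, but the conductor at $\infty$ is unbounded.
\end{enumerate}
\end{Theorem}

A strictly compatible $\lambda$-adic system lifting $(\rho_\lambda)$ would have
the polynomials $P_x$ for almost all $x$. So (1), (2) and (3) contradict the
analogues of Khare's lifting, purity and bounded conductor conjectures
respectively. The construction rests on the fact that finitely many Frobenius
classes can be prescribed freely.

\begin{Lemma}\label{interpolate}
Let $L/k$ be finite, let $o$ be a place of $K$, and let $\Sigma$ be a finite set
of places not containing $o$. For $x\in\Sigma$ let $\gamma_x\in\SL_r(L)$. There
is an absolutely irreducible representation $\rho:G_K\to\SL_r(L)$, unramified
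outside $o$, such that $\rho(\Fr_x)$ is conjugate to $\gamma_x$ in $\GL_r(L)$ for
$x\in\Sigma$, and
$$u_o(\rho)\le C\,(1+\deg\Sigma/\deg o).$$
Here $C$ depends only on $r$ and $q$.
\end{Lemma}

\begin{proof}
There are places of every degree. So we can enlarge $\Sigma$ to a set $\Sigma'$
by two new places, different from $o$, with $\deg\Sigma'\le3\deg\Sigma+6$. At the
first we prescribe an element of $\SL_r(L)$ with irreducible characteristic
polynomial. One exists because the extension of $L$ of degree $r$ has
$1+|L|+\cdots+|L|^{r-1}$ elements of norm one, which is more than the number of
non-zero elements in its proper intermediate fields. At the second we prescribe
a unipotent Jordan block.

A representation containing these two classes is irreducible. Its field of
endomorphisms acts on the one-dimensional fixed space of the Jordan block, so it
equals $L$. Thus the representation is absolutely irreducible.

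For $x\in\Sigma'$, the element $\gamma_x$ defines a representation of the Galois
group of $k_x$. It corresponds to a free $\tau$-module over $k_x\otimes L$. The
determinant is trivial, so in a suitable basis $\tau$ has a matrix
$\Phi_x\in\SL_r(k_x\otimes L)$.

By Gaussian elimination there is a list of off-diagonal positions, of length $n$
depending only on $r$, such that every element of $\SL_r$ over any field is a
product of $n$ elementary matrices in these positions. This also holds over the
product of fields $\prod_{x\in\Sigma'}k_x\otimes L$. Write $(\Phi_x)$ in this
way. For $m=\lceil\deg\Sigma'/\deg o\rceil$, the space
$H^0(\mathbb P^1,\O(mo))\otimes L$ maps onto this product. Lifting the elementary
matrices gives a matrix $\Phi$ of determinant one, regular outside $o$, that
reduces to each $\Phi_x$. Both $\Phi$ and $\Phi^{-1}$ have poles of order at most
$nm$ at $o$. By Lemma \ref{break}, the representation given by $\Phi$ has all the
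required properties.
\end{proof}

\medskip

\emph{Proof of Theorem \ref{examples}.}

Let $\chi_\lambda$ be the character given by $(t-\theta)^{q-1}\bmod\lambda$,
which is the $(q-1)$-st power of the Carlitz character. It is tame, and for
finite $x\ne\lambda$ it is unramified with
$\chi_\lambda(\Fr_x)=x(t)^{q-1}\bmod\lambda$. Dividing the basis vector by
$\theta$ changes the matrix to $(1-t/\theta)^{q-1}$, so $\chi_\lambda$ is split at
$\infty$.

We build the system in stages. At each stage we have chosen $P_x$ for $x$ in a
finite set $\Sigma$ and $\rho_\lambda$ for $\lambda$ in a finite set $\Lambda$.
These choices are compatible with each other, and they satisfy
$P_x(0)=(-1)^rx(t)^{r(q-1)}$ and $\det\rho_\lambda=\chi_\lambda^r$. Both sets are
empty at the start. There are two moves.

\emph{Adding $\lambda$.} For $x\in\Sigma\setminus\{\lambda\}$, let
$\gamma_x\in\SL_r(k_\lambda)$ be the companion matrix of $P_x\bmod\lambda$ divided
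by $x(t)^{q-1}$. In cases (1) and (2), prescribe also $\gamma_\infty=1$ and take
$o=\lambda$. In case (3) take $o=\infty$. Let $\rho$ be given by Lemma
\ref{interpolate}, and put $\rho_\lambda=\rho\otimes\chi_\lambda$.

\emph{Adding $x$.} Let $\Pi=\prod_{\lambda\in\Lambda}\lambda(t)$. By the Chinese
remainder theorem, we can choose the coefficients of $T,\ldots,T^{r-1}$ in $P_x$,
of degree at most $\deg\Pi$, so that $P_x$ reduces to the characteristic
polynomial of $\rho_\lambda(\Fr_x)$ for all $\lambda\in\Lambda\setminus\{x\}$. Let
$-a_x$ be the coefficient of $T^{r-1}$. We are still free to replace $a_x$ by
$a_x+\Pi$, and this changes its class modulo $\lambda^2$ for each
$\lambda\in\Lambda$.

There are only countably many pairs $(\lambda,\varphi)$ in which
$\varphi:G_K\to k[t]/\lambda^2$ is a locally constant class function. List them
so that each occurs infinitely often. When adding $x$, look at the first entry
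$(\lambda,\varphi)$ not yet crossed out. If $\lambda\in\Lambda$ and $\varphi$
factors through a finite Galois group unramified at $x$, choose $a_x$ with
$a_x\not\equiv\varphi(\Fr_x)\pmod{\lambda^2}$ and cross the entry out.

Perform the moves in any order that exhausts the places and the primes. This
gives a compatible system, and every entry is eventually crossed out. Suppose
that a $\lambda$-adic representation had the polynomials $P_x$ for almost all
$x$. By Chebotarev's theorem, its trace modulo $\lambda^2$ would be one of the
functions $\varphi$. But $\varphi(\Fr_x)\not\equiv a_x$ for infinitely many $x$.
So there is no such representation.

It remains to choose the order. In cases (1) and (3), add $\lambda$ only after
all $x$ with $\deg x<\deg\Pi+\deg\lambda$ have been added. Then
$\deg\Pi\le\deg x$ whenever $x$ is added. So the Newton polygon of $P_x$ at
infinity is a line segment, and the roots have the stated absolute value. This
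proves (1). In case (3), condition (W) holds and the system is not motivic, so
(R) fails by Theorem \ref{main}. Since $\rho_\lambda$ is tame at $\lambda$, the
conductor at $\infty$ is unbounded.

In case (2), add $x$ only after all $\lambda$ with
$\deg\lambda<\deg\Sigma+\deg x$ have been added. Then $\deg\Sigma\le\deg\lambda$
whenever $\lambda$ is added, and the highest breaks are bounded by Lemma
\ref{interpolate}. So (R) holds, and (W) fails by Theorem \ref{main}. \qed

\begin{Remarks}
\begin{enumerate}
\item Theorem \ref{bundle} also applies to systems with a defect set, and it
needs rather few primes. For example, if $E=k(t)$ and
$N_\lambda=O(\deg\lambda)$, then (\ref{many}) holds as soon as the number of
primes of degree $n$ in $\Lambda$ tends to infinity with $n$.

\item For systems satisfying (W), Theorem \ref{main} gives a gap in the growth of
conductors: if $\ff(\rho_\lambda)=o(|\lambda|^{1/2})$, then
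$\ff(\rho_\lambda)=O(\log|\lambda|)$. The exponent $1/2$ comes from the square in
Lemma \ref{size}. We do not know whether it is optimal.

\item Khare's original conjectures for number fields are not affected by these
results. Both the proof of Theorem \ref{main} and the interpolation in Lemma
\ref{interpolate} use the description of Galois representations by
$\tau$-modules, which is special to equal characteristic.
\end{enumerate}
\end{Remarks}

\end{document}
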